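# On the rigidity of curves of energy wells

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider elastic phases whose stress-free metrics fill a Lipschitz curve. Suppose that each phase stretches some plane uniformly more than all earlier phases. Then, in every dimension, the phases form no stress-free microstructure and every stress-free deformation has a Hölder continuous gradient. The wells need not be separated, the curve need not be differentiable, and the strains may be large. For a segment of metrics the hypothesis is exactly the absence of rank-one connections. In every periodic geometry the effective energy is at least a fixed multiple of the uniform-strain bound. A curve in three dimensions shows that the absence of rank-one connections does not suffice in general.

## Results and open questions

| Section | Result |
|---|---|
| 1 | Along an ordered curve of wells, every zero-energy Young measure is the gradient of a $C^{1,\beta}$ map. Entire solutions are affine. |
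| 2 | The effective energy of these phases is determined up to a constant factor, for all geometries and all finite deformations. |
| 3 | A connected family of wells in space can have microstructure without any rank-one connection. |
| Open | We have no necessary and sufficient condition for a general curve. We do not prove that laminates are optimal at positive energy, and we do not settle Morrey's problem on $\mathbb R^{2\times2}$. |

Fix $n\ge2$, a compact interval $J$, and an $L$-Lipschitz curve $G(t)$, $t\in J$, of positive-definite symmetric matrices. We may take $L\ge\sqrt n$. The wells are
$$K_t=SO(n)\,G(t)^{1/2},\qquad K=\bigcup_{t\in J}K_t .$$
Matrix norms are Frobenius norms. Constants may depend on the curve. The standard results (S1) to (S4) are stated at the end.

A *relaxed solution* on a ball is the Young measure $(\nu_x)$ of a sequence $Du_k$ with $\operatorname{dist}(Du_k,K)\to0$ in $L^2$. Its barycenter is the gradient of a Lipschitz map $u$. Exact solutions of $Du\in K$ and homogeneous gradient Young measures on $K$ are examples. The class is closed under restriction, rescaling and, by diagonal selection, weak limits.

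We write $\langle\phi\rangle_B=|B|^{-1}\int_B\int\phi\,d\nu_x\,dx$. For continuous $\phi$ of at most quadratic growth this is the limit of the means of $\phi(Du_k)$. The same bracket denotes the mean of an ordinary function. Put
$$\operatorname{osc}_q(\phi,B)=\big\langle|\phi-\langle\phi\rangle_B|^q\big\rangle_B^{1/q},\qquad p=\frac{2n}{n+1}.$$

## 1. No microstructure along an ordered curve

*When does the failure of lamination among frame-indifferent wells exclude every microstructure?*

This is the zero-energy, finite-strain form of Milton's first problem [1]. For quadratic wells, Bogdan [2] shows that laminates can be beaten with four potentials in the plane.

Šverák proved that connected subsets of $\mathbb R^{2\times2}$ without rank-one connections have no microstructure [3]. In space the classical connected example is the conformal curve $G(t)=tI$, treated by Gehring and Reshetnyak [4]. For two wells without a rank-one connection, Kinderlehrer conjectured that there is no microstructure. Matos [5] and Dolzmann, Kirchheim, Müller and Šverák [6] proved this under restrictions on the stretches, and quantitative versions are in [7]. The polyconvex hull of two such wells can be nontrivial [6], so the minors relations alone are insufficient. Three pairwise incompatible wells can have microstructure [8].

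We treat a continuum of wells, where no gap separates one phase from the others. Call the curve **ordered** if there is $\ell>0$ such that each $s\in J$ has a two-dimensional subspace $V_s$ with
$$\xi\cdot\big(G(t_2)-G(t_1)\big)\xi\ \ge\ (t_2-t_1)|\xi|^2\qquad(\xi\in V_s,\ \ t_1\le t_2,\ \ |t_2-s|\le\ell).\tag{1}$$
The plane may turn with $s$. By compactness, a $C^1$ curve is ordered after rescaling its parameter if, for each $s$, the forms $G'(s)$ and $G(s)-G(t)$, $t<s$, are positive definite on a common plane. A polygon through finitely many metrics that increase strictly on a fixed plane is also ordered.

**Theorem 1.** *Let the curve be ordered. There are $\beta>0$ and $C$ such that every relaxed solution on a ball $B_r$ satisfies*
$$\nu_x=\delta_{Du(x)}\ \text{ a.e.},\qquad [Du]_{C^\beta(B_{r/2})}\le Cr^{-\beta}.$$
*In particular, gradients approaching $K$ in $L^2$ are strongly precompact, the quasiconvex hull of $K$ is $K$, and every solution of $Du\in K$ on $\mathbb R^n$ is affine.*

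**Corollary 2.** *For a segment joining distinct metrics $G_0,G_1$, the conclusion of Theorem 1 holds exactly when the two end wells have no rank-one connection. On any ordered curve, a solution on a connected open set that uses only a totally disconnected set of phases is affine.*

*Proof.* Two wells are rank-one connected exactly when their metrics agree on a hyperplane. For $G_1-G_0$ this means that it has at most one eigenvalue of each sign. In that case a simple laminate violates the conclusion. Otherwise one of $\pm(G_1-G_0)$ is positive definite on a plane, and (1) holds after reparametrization. For the last assertion, the phase is continuous by Theorem 1, hence constant, and (S1) applies. ∎

The corollary contains Kinderlehrer's statement as its two-point case.

By (1), the parameter $t$ is a Lipschitz function on $K$. We call it the *height*. Call a direction *admissible* for a plane if it contains a unit vector within $1/(4L)$ of a unit vector of that plane. For such directions (1) holds with an extra factor $1/2$ on the right.

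The proof works at the highest well that occurs in a ball. Near that well we prove a Harnack inequality. We then show that proximity to it propagates across the ball.

### The linearized inclusion

The planar part of the next proof is the usual difference-quotient argument for elliptic inclusions. Tilting the plane gives the estimate in $n$ dimensions.

**Lemma 3.** *Let $g:\mathbb R\to\operatorname{Sym}(n)$ be $L$-Lipschitz, with $g(0)=0$ and $g(t_2)-g(t_1)\ge(t_2-t_1)I$ on a plane $V$ for all $t_1\le t_2$. Suppose that $z\in W^{1,2}(B_1;\mathbb R^n)$ and*
$$Dz+Dz^T=g(\omega).\tag{2}$$
*Then $\|\omega\|_{C^\alpha(B_{1/2})}\le C\|\omega\|_{L^2(B_1)}$. If $\omega$ does not change sign, then $\sup_{B_{1/2}}|\omega|\le C\inf_{B_{1/2}}|\omega|$. The constants $\alpha>0$ and $C$ depend only on $n,L$.*

*Proof.* Take orthonormal $e_1,e_2\in V$. Choose a basis $\xi_1,\dots,\xi_n$ of unit vectors so close to $e_1$ that each plane $P_i=\operatorname{span}(\xi_i,e_2)$ consists of admissible directions.

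*Slices.* On almost every translate of $P_i$, the in-plane part $y$ of $z$ is in $W^{1,2}$. Let $X$ be the difference of two values of $Dy$. Its symmetric part $X_s$ is zero or definite, with eigenvalues in bounded ratio. Since $\det X=\det X_s+\frac12|X-X_s|^2$, we have $|X|^2\le C\det X$.

Thus the difference quotients of $y$ are uniformly quasiregular. By (S3), $y\in W^{2,2}_{\rm loc}$ and $\partial_{\xi_i}y$ is quasiregular. Its component $\frac12\xi_i\cdot g(\omega)\xi_i$ solves a uniformly elliptic equation in divergence form. This component is a bi-Lipschitz function of $\omega$ that vanishes at zero. Hence the local $L^2$ to $L^\infty$ bound, the Hölder estimate and Harnack's inequality hold for $\omega$ on almost every slice.

*Combining the planes.* Let $\mu_i$ be the uniform probability on a small centered square in $P_i$ with one side parallel to $\xi_i$. The slice bound gives $\omega^2\le C\,\omega^2*\mu_i$ almost everywhere in the interior. Iterate over $i$. The convolution $\mu_1*\dots*\mu_n$ has bounded density because the $\xi_i$ form a basis. Therefore $\|\omega\|_{L^\infty(B_{7/8})}\le C\|\omega\|_{L^2(B_1)}$.

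The Hölder estimates in the directions $\xi_i$ are now uniform, so $\omega$ has a Hölder continuous representative with the stated bound. By continuity, Harnack's inequality holds on every slice. Any two points of $B_{1/2}$ are joined in $B_{3/4}$ by a bounded number of short steps in these directions. ∎

**Lemma 4.** *Let $u_k\in W^{1,2}(B_1;\mathbb R^n)$, let $\tau_k:B_1\to J$ be measurable, and put $d_k=\operatorname{dist}(Du_k,K_{\tau_k})$. Suppose that $s_k\in J$, $\varepsilon_k\downarrow0$, and*
$$\|\tau_k-s_k\|_{L^2}=O(\varepsilon_k),\qquad \|d_k\|_{L^2}=o(\varepsilon_k).$$
*Then a subsequence of $\omega_k=(\tau_k-s_k)/\varepsilon_k$ converges in $L^p$ to a function $\omega$ as in Lemma 3.*

*Proof.* By (S1) there is $A_k\in K_{s_k}$ with $\|Du_k-A_k\|_{L^2}=O(\varepsilon_k)$. Put $z_k=A_k^T(u_k-A_kx)/\varepsilon_k$. Extend $G$ beyond $J$ with derivative $I$, and set
$$g_k(\omega)=\big(G(s_k+\varepsilon_k\omega)-G(s_k)\big)/\varepsilon_k .$$
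Expanding $Du_k^TDu_k$ about $A_k$ gives
$$Dz_k+Dz_k^T-g_k(\omega_k)\to0\quad\text{in }L^1 .$$
Along a subsequence, $V_{s_k}\to V$, $g_k\to g$ locally uniformly, and $Dz_k\rightharpoonup Dz$ in $L^2$. The pair $(g,V)$ satisfies the hypotheses of Lemma 3.

The Young measure $\mu_x$ of $(Dz_k,\omega_k)$ is supported on $Z+Z^T=g(\omega)$. Let a prime denote compression to $V$. By (S2), for almost every $x$,
$$0=\iint\det(Z-\tilde Z)'\,d\mu_x\,d\mu_x\ \ge\ \tfrac14\iint(\omega-\tilde\omega)^2\,d\mu_x\,d\mu_x .$$
Thus $\omega_k$ converges in measure. It converges in $L^p$ because $p<2$, and (2) holds in the limit. ∎

If $s_k=\langle\tau_k\rangle_{B_1}$ and $\varepsilon_k=\operatorname{osc}_2(\tau_k,B_1)$, the two lemmas give, along the subsequence,
$$\operatorname{osc}_p(\tau_k,B_\theta)\le\big(C\theta^\alpha+o(1)\big)\varepsilon_k\qquad(0<\theta\le\tfrac12).\tag{3}$$

### A Harnack inequality below the highest well

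Convergence in $L^p$ does not control rare visits to distant wells. One minor controls them, provided that the reference well is close to the top.

**Lemma 5.** *Let a relaxed solution on $B_{2r}$ have heights at most $b\in J$. For $s\in J$ with $b-\ell\le s\le b$,*
$$\langle|t-s|^2\rangle_{B_r}\le C(b-s)\,\langle|t-s|^2\rangle_{B_{2r}}+C\,\langle|t-s|^p\rangle_{B_{2r}}^{2/p}.\tag{4}$$

*Proof.* Take $r=1$. Apply (S1) to the generating sequence and pass to the limit. For $q=p$ and $q=2$ this gives $A\in K_s$ with
$$\langle|F-A|^q\rangle_{B_2}\le C\langle|t-s|^q\rangle_{B_2}.\tag{5}$$
The matrix chosen for $q=p$ also serves for $q=2$, since the two choices differ by at most $C\langle|t-s|^2\rangle_{B_2}^{1/2}$.

For $F\in K_t$ put $X=F-A$. Then $A^TX+X^TA=G(t)-G(s)-X^TX$. Compress to $V_s$ and write $H=(G(t)-G(s))'$ and $Y=(X^TX)'\ge0$. For $t\le b$,
$$4\det(A^TX)'\ \ge\ \det H-\operatorname{cof}H:Y+\det Y\ \ge\ (t-s)^2-C(b-s)|X|^2 .\tag{6}$$
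Indeed $\det H\ge(t-s)^2$ by (1). If $t\le s$, then $H\le0$ and the term $-\operatorname{cof}H:Y$ is nonnegative. If $t>s$, then $|H|\le L(b-s)$.

Let $y_k$ be the $V_s$-component of $A^T(u_k-Ax)$, normalized to have mean zero. Then $\det(A^T(Du_k-A))'$ is its Jacobian in the $V_s$ variables. Integrate this Jacobian against a nonnegative cutoff equal to one on $B_1$, and integrate by parts. The Sobolev conjugate and the Hölder conjugate of $p$ both equal $2n/(n-1)$. The result is therefore at most
$$C\|y_k\|_{2n/(n-1)}\|Dy_k\|_p\le C\|Du_k-A\|_p^2 .$$
Pass to the limit and use (5) and (6). ∎

For a solution with heights at most $b$, define its *depth* and *excess* by
$$m(B)=\langle b-t\rangle_B,\qquad E(B)=\operatorname{osc}_2(t,B).$$
They satisfy $E(B)^2\le|J|\,m(B)$.

**Proposition 6.** *There are $\eta,\beta>0$ and $C$ with the following property. If a relaxed solution on $B_1$ has heights at most $b\in J$ and $m(B_1)\le\eta$, then $\nu_x=\delta_{Du(x)}$ on $B_{1/2}$. Moreover $w=b-t(Du)$ satisfies*
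$$[Du]_{C^\beta(B_{1/2})}\le CE(B_1),\qquad \sup_{B_{1/4}}w\le C\inf_{B_{1/4}}w .\tag{7}$$

*Proof.* *Decay of the excess.* We follow the blow-up scheme of Evans [9]. We claim that there are $\theta\in(0,1/4)$ and $\eta_0>0$ such that
$$m(B_r)\le\eta_0\quad\Longrightarrow\quad E(B_{\theta r})\le\tfrac12E(B_r).\tag{8}$$
Fix $\theta$, and suppose that solutions $\nu^k$ on $B_1$ violate the conclusion while their depths tend to zero. Their excesses $\varepsilon_k$ are positive and tend to zero.

Take $u_k$ from a generating sequence of $\nu^k$, and let $\tau_k$ be the height of a nearest point of $K$ to $Du_k$. Choose $u_k$ so far out that $\|d_k\|_{L^2}=o(\varepsilon_k)$. Require also that the oscillations of $\tau_k$ on $B_1$ and $B_{2\theta}$ agree with those under $\nu^k$ up to $o(\varepsilon_k)$. By (3),
$$\operatorname{osc}_p(t,B_{2\theta})\le(C\theta^\alpha+o(1))\varepsilon_k\quad\text{under }\nu^k .$$
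Apply (4) on $B_{2\theta}$ with $s=\langle t\rangle_{B_{2\theta}}$. The first term on its right is $o(\varepsilon_k^2)$, because $b-s=m(B_{2\theta})\to0$. Hence $E(B_\theta)\le(C\theta^\alpha+o(1))\varepsilon_k$, with $C$ independent of $\theta$. A sufficiently small $\theta$ gives a contradiction and proves (8).

We also have $|m(B_{\theta r})-m(B_r)|\le\theta^{-n/2}E(B_r)$. For small $\eta$ we can therefore iterate (8) indefinitely about each $x\in B_{1/2}$. This gives $E(B_r(x))\le Cr^\beta E(B_1)$ for $r\le1/2$. By (5), the same bound holds for $\operatorname{osc}_2(F,B_r(x))$. Lebesgue differentiation shows that $\nu_x$ is a Dirac mass, and Campanato's criterion gives the first estimate in (7).

*Harnack's inequality.* Let $h=w+\sigma$ with $\sigma>0$, and put $\delta(x)=\frac12-|x|$. Let $\rho(x)$ be the largest radius not exceeding $\delta(x)$ such that $h\le2h(x)$ on $B_{\rho(x)}(x)$. Uniform continuity gives
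$$\lambda=\inf_{B_{1/2}}\rho/\delta>0 .$$
It suffices to bound $\lambda$ below independently of the solution, $b$ and $\sigma$. A chain of balls and the limit $\sigma\downarrow0$ then give the second estimate in (7).

Suppose that $\lambda_k\to0$. Choose $x_k$ with $\rho_k=\rho(x_k)\le2\lambda_k\delta(x_k)$, and put $\varepsilon_k=h(x_k)$. On the closed ball of radius $\rho_k$ about $x_k$, the maximum of $h$ is $2\varepsilon_k$. The Hölder bound gives $\varepsilon_k\le C\rho_k^\beta\to0$.

Fix a large $R$. For large $k$, every point $y\in B_{R\rho_k}(x_k)$ has $\rho(y)\ge\lambda_k\delta(x_k)/2\ge\rho_k/4$. Thus $h\le C_R\varepsilon_k$ on this ball. Rescale it to $B_R$. By the first estimate in (7), the functions $w/\varepsilon_k$ are equicontinuous on $B_{R/2}$. A uniform limit $\hat w$ satisfies
$$\hat w\ge0,\qquad \hat w(0)\le1,\qquad \max_{\overline B_1}\hat w-\hat w(0)=1 .$$
Lemma 4, with $s_k$ equal to the upper height $b$, shows that $-\hat w$ solves a system (2). Lemma 3 gives first $\hat w\le C$ on $B_{R/4}$, and then $|\hat w-\hat w(0)|\le CR^{-\alpha}$ on $B_1$. These constants are independent of $R$, which is a contradiction for large $R$. ∎

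### Propagation from the highest well

The next proof is a local form of the Busemann-function argument for Lipschitz functions. Directions in which one well is longest also underlie the multiwell estimates of Chermisi and Conti [10].

**Lemma 7.** *Let a relaxed solution on a ball $B$ have heights at most $b\in J$. If its depth vanishes on some smaller ball, then $m(B)=0$.*

*Proof.* Let $O$ be the union of the balls of zero depth, and suppose that $O\ne B$. Choose a ball $B^*\subset O$ touching $\partial O$ at a point of $B$, and make this point the origin. By (5), after subtracting a constant, $u(x)=Ax$ on $B^*$ with $A\in K_b$.

For every $F\in K_t$ with $t\le b$, and every $\zeta$ admissible for $V_b$,
$$|F\zeta|^2\le|A\zeta|^2-\tfrac12(b-t)|\zeta|^2 .\tag{9}$$
Consequently $|u(x)-u(y)|\le|A(x-y)|$ whenever $x-y$ is admissible.

The plane $V_b$ contains a vector $\xi$ tangent to $B^*$ at the origin. Normalize it so that $a=A\xi$ has length one. For small $y$ put $\sigma=|y|^{1/2}$. There are points $x_\pm=\pm\sigma\xi+O(\sigma^2)$ in $B^*$. The vectors $y-x_\pm=\mp\sigma\xi+O(\sigma^2)$ are admissible, so
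$$\mp a\cdot\big(u(y)-Ax_\pm\big)\le|A(y-x_\pm)|=\mp a\cdot A(y-x_\pm)+O(\sigma^3).$$
The two signs give $|a\cdot(u(y)-Ay)|\le C|y|^{3/2}$.

By (9), $1-a\cdot F\xi\ge c(b-t)$. Averaging and using the divergence theorem gives
$$c\,m(B_r)\le-\big\langle\partial_\xi\,[a\cdot(u-Ay)]\big\rangle_{B_r}\le Cr^{1/2}.$$
Proposition 6 therefore applies on a small ball $B_r$. Since $B_{r/4}$ meets $B^*$, Harnack's inequality gives $w=0$ on $B_{r/4}$. Thus $0\in O$, a contradiction. ∎

**Proof of Theorem 1.** *Any mass near the top forces small depth.* We claim that there is $\delta>0$ with the following property. If a relaxed solution on $B_3$ has heights at most $b\in J$, then
$$\int_{B_1}\nu_x(\{t>b-\delta\})\,dx>0\quad\Longrightarrow\quad m(B_1)\le\eta .\tag{10}$$
Put $\eta'=2^{-n}\eta$, and suppose that (10) fails for some $\delta<\eta'$. Let $u_k$ generate the solution. Let $d_k$ be the distance of $Du_k$ to the wells of height at most $b$, and let $b-w_k$ be the height of a nearest point in those wells. Then $d_k\to0$ in $L^2$.

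By the maximal inequality, there are $\gamma_k\to0$ such that the maximal function of $\mathbf 1_{B_3}d_k^2$ exceeds $\gamma_k$ only on sets of measure tending to zero. Let $S_k$ consist of the remaining points of $B_1$ that are Lebesgue points of $w_k$ and have $w_k<\delta$. Then $|S_k|\ge\kappa$ for some $\kappa>0$ and all large $k$.

For $x\in S_k$, the mean of $w_k$ on $B_r(x)$ is below $\eta'$ for small $r$. It exceeds $\eta'$ at $r=2$ when $k$ is large. Choose $r_x<2$ at which it equals $\eta'$. Vitali's lemma gives points $x_i$ such that the balls of radii $r_{x_i}/25$ are disjoint and those of radii $r_{x_i}/5$ cover $S_k$. Since $\sum r_{x_i}^n\le C$, one of them satisfies
$$|S_k\cap B_{r_{x_i}/5}(x_i)|\ge c\,\kappa\,r_{x_i}^n .$$
Rescale $B_{r_{x_i}}(x_i)$ to the unit ball and let $k\to\infty$. The limit is a relaxed solution with heights at most $b$ and depth $\eta'$. It has positive mass on $\{b-t\le\delta\}$ over $B_{1/5}$. Proposition 6 gives $w\le C\delta$ on $B_{1/4}$, with $C$ independent of $\kappa$.

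If (10) failed for every $\delta$, we could let $\delta\to0$ along a sequence on which $b$ converges. The limit would have $m(B_{1/4})=0$ and $m(B_1)=\eta'$. This contradicts Lemma 7 and proves (10).

*Choosing a scale.* Let $\nu$ be any relaxed solution on $B_1$, and fix $x\in B_{1/2}$. Let $b_j$ be the essential supremum of its heights on the ball of radius $3^{-j}/2$ about $x$. These numbers are nonincreasing. Hence $b_j-b_{j+1}<\delta$ for some $j\le|J|/\delta+1$.

Apply (10), rescaled, with $b=b_j$. The depth on the next smaller ball is at most $\eta$, and Proposition 6 applies there. The radius of this ball is bounded below independently of $x$ and $\nu$. This proves the estimate on $B_{1/2}$.

Rescaling and covering give the assertion on every ball. Dirac Young measures and equi-integrability give strong compactness. Constant families give the statement about the hull, and the limit $r\to\infty$ gives the statement about entire solutions. ∎

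## 2. The energy of a composite at finite strain

*Can the energy of a mixture of these phases be bounded independently of its geometry?*

Yes. This gives bounds of the kind requested in Milton's twelfth problem [1], which Bogdan [2] answers for several specified phase laws. Here the phases have different stress-free shapes, and their number may be infinite.

**Theorem 8.** *Let the curve be ordered. There is $C$ with the following property. If $\tau:\mathbb R^n\to J$ is measurable, and $\tau$ and $u-Fx\in W^{1,2}_{\rm loc}$ are periodic on a cube $Q$, then*
$$\langle|Du-F|^2\rangle_Q+\operatorname{osc}_2(\tau,Q)^2\le C\,\big\langle\operatorname{dist}^2(Du,K_\tau)\big\rangle_Q .\tag{11}$$
*Hence the effective energy $W_*(F)$, the infimum of the last mean over all cubic supercells, satisfies*
$$c\,\big\langle\operatorname{dist}^2(F,K_\tau)\big\rangle_Q\le W_*(F)\le\big\langle\operatorname{dist}^2(F,K_\tau)\big\rangle_Q .$$
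*The quasiconvex envelope of $\operatorname{dist}^2(\cdot,K)$ is at least $c\operatorname{dist}^2(\cdot,K)$.*

*Proof.* Scale $Q$ to the unit cube. Put $d=\operatorname{dist}(Du,K_\tau)$, $X=Du-F$ and $\bar\tau=\langle\tau\rangle_Q$. Since $K$ is bounded, (11) is immediate when $\|d\|_2\ge1$. Otherwise $F$ is bounded. The truncation in (S4) then changes $Du$ by at most $C\|d\|_2$ in $L^2$, and reduces us to $|Du|\le C$.

*Oscillation on an arbitrary ball.* We use the sharp-function method of Iwaniec [11]. Let $\tau^\#(x)$ be the supremum of $\operatorname{osc}_1(\tau,B)$ over balls containing $x$. Let $M_2\phi(x)$ be the corresponding supremum of $\langle\phi^2\rangle_B^{1/2}$. We show that, for every $\varepsilon>0$,
$$\tau^\#\le\varepsilon M_2(\tau-\bar\tau)+C_\varepsilon M_2d .\tag{12}$$
Choose $\theta$ with $C\theta^\alpha<\varepsilon$ in (3). Given a ball $B$, let $B'$ be its concentric enlargement by $1/\theta$. Put $E=\operatorname{osc}_2(\tau,B')$ and $D=\langle d^2\rangle_{B'}^{1/2}$.

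By (3) and contradiction, there is $\varepsilon_1>0$ such that $E\le\varepsilon_1$ and $D\le\varepsilon_1E$ imply $\operatorname{osc}_1(\tau,B)\le\varepsilon E$. If $D>\varepsilon_1E$, then $\operatorname{osc}_1(\tau,B)\le\theta^{-n/2}D/\varepsilon_1$.

It remains to treat $E>\varepsilon_1$. Choose $R$ so large that Theorem 1 bounds the height oscillation on $B_1$ by $\varepsilon_1/2$ for all relaxed solutions on $B_R$. By compactness there is $\varepsilon_2>0$ such that $E>\varepsilon_1$ forces $\langle d^2\rangle_{RB'}^{1/2}\ge\varepsilon_2$. Since $\operatorname{osc}_1(\tau,B)\le|J|$, this proves (12).

Take $L^4$ norms in (12), use (S4), and absorb the first term by choosing $\varepsilon$ small. Then use (S1) with the well $K_{\bar\tau}$ and the identity $F=\langle Du\rangle_Q$. We obtain
$$\|\tau-\bar\tau\|_4+\|X\|_4\le C\|d\|_4 .\tag{13}$$

*The quadratic estimate.* Let $Z$ be the compression of $F^TX$ to $V_{\bar\tau}$. Periodicity gives $\langle Z\rangle_Q=0$ and $\langle\det Z\rangle_Q=0$. Thus $\det(Z(x)-Z(y))$ has mean zero on $Q\times Q$. Also
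$$Z+Z^T=(G(\tau)-F^TF)'+O(d+|X|^2).$$
Put $e=d^2+|X|^4+|\tau-\bar\tau|^4$. If $\tau(x)$ and $\tau(y)$ are both within $\ell$ of $\bar\tau$, then (1) gives
$$\det\big(Z(x)-Z(y)\big)\ge\tfrac18|\tau(x)-\tau(y)|^2-C\big(e(x)+e(y)\big).$$
For all other pairs, $e(x)+e(y)\ge\ell^4$, and the inequality holds by boundedness.

Integrating and using (13) gives $\|\tau-\bar\tau\|_2^2\le C\langle d^2+d^4\rangle_Q\le C\|d\|_2^2$. Another application of (S1) bounds $\|X\|_2$ and proves (11).

The lower bound for $W_*$ follows from $\operatorname{dist}(F,K_\tau)\le|X|+d$. The upper bound uses $u=Fx$. For the envelope, let $\tau$ be the height of a nearest point of $K$ to $Du$. ∎

## 3. A connected family with microstructure

*Is it enough that each pair of phases be ordered on its own plane?*

No. The example joins the four wells of a Tartar square [12] by an arc that creates no rank-one connection. Thus Šverák's planar theorem does not extend to all connected frame-indifferent sets in space.

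**Theorem 9.** *For $n=3$ there are Lipschitz curves of diagonal metrics, arbitrarily close to $I$, such that $G(t)-G(s)$ has two positive eigenvalues whenever $s<t$, but the rank-one convex hull of $K$ is strictly larger than $K$.*

*Proof.* *The curve.* Let $\pi:[-4,2]\to\mathbb R^2$ traverse the following three polygons in succession.

| Parameter | Vertices | Increasing coordinate |
|---|---|---|
| $[-4,-2]$ | $(10,-6),\ (-6,-4),\ (-4,6)$ | second |
| $[-2,0]$ | $(-4,6),\ (-3,-2),\ (11,-3),\ (12,-12)$ | first |
| $[0,2]$ | $(12,-12),\ (14,-1),\ (-2,0)$ | second |

For $\varepsilon>0$ put $G(t)^{1/2}=\exp\big(\varepsilon\operatorname{diag}(\pi(t),t)\big)$. The third entry increases strictly. We check that some coordinate of $\pi(t)$ exceeds that of $\pi(s)$ whenever $s<t$. The table covers pairs in the same polygon.

The first edge of the first polygon has $\pi_1\le10$ and $\pi_2\le-4$. Every point of the second polygon has $\pi_1\ge11$ or $\pi_2\ge-3$. The other edge of the first polygon has $\pi_1\le-4$, which all later points of the second exceed.

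On the first edge of the third polygon, $\pi_1$ exceeds all its earlier values. The last edge has $\pi_1\ge-2$ and $\pi_2\ge-1$. Every point of the first two polygons has $\pi_1\le-3$ or $\pi_2\le-2$. This completes the check.

*Averaging twins.* Let $f$ be rank-one convex and frame-indifferent on $2\times2$ matrices, and write $f(F)=\phi(F^TF)$ for $\det F>0$. Let $H$ have eigenvalues $\mu$ and $\mu^{-1}$. In a basis bisecting its eigenvectors, $H$ and $H^{-1}$ are the metrics of
$$c^{-1/2}\begin{pmatrix}c&\pm s\\0&1\end{pmatrix},\qquad c=\tfrac12(\mu+\mu^{-1}),\qquad s^2=c^2-1 .$$
These matrices differ by rank one. Their mean has metric $H_1=\operatorname{diag}(c,c^{-1})$. Exchanging the basis vectors gives $H_1^{-1}$ in the same way. Therefore
$$\phi(H_1)+\phi(H_1^{-1})\le\phi(H)+\phi(H^{-1}).$$
Iteration sends $\mu$ to one and gives $2\phi(I)\le\phi(H)+\phi(H^{-1})$. The same recursion appears in the finite-stroke construction of [2].

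Now let $f$ be rank-one convex and frame-indifferent on $3\times3$ matrices. Put $\psi(v)=f(e^{\varepsilon\operatorname{diag}v})$. Right multiplication by a fixed diagonal matrix preserves both properties of $f$. Hence $\psi$ is midpoint convex in the directions $(1,-1,0)$ and $(1,0,-1)$.

*The cycle.* Consider the points
$$(0,0,0),\quad(6,-6,0),\quad(8,-6,-2),\quad(2,0,-2).$$
Read cyclically, each is the midpoint of its predecessor and, respectively,
$$(-2,0,2),\quad(12,-12,0),\quad(10,-6,-4),\quad(-4,6,-2).$$
The latter points lie on the curve $(\pi(t),t)$. All four segments have one of the two directions above. The largest value of $\psi$ on the first list is therefore at most $\max_Kf$. In particular $f(I)\le\max_Kf$.

For an arbitrary rank-one convex $f$, apply this to $\max_{R\in SO(3)}f(R\,\cdot)$. Thus $I$ belongs to the rank-one convex hull. It is not in $K$, because $\pi(0)\ne0$. ∎

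## Rigidity, compactness and maximal estimates

**(S1)** Let $\Omega$ be a ball or a cube, $1<q<\infty$, $s\in J$ and $u\in W^{1,q}(\Omega;\mathbb R^n)$. There is $A\in K_s$ with
$$\|Du-A\|_{L^q(\Omega)}\le C_q\|\operatorname{dist}(Du,K_s)\|_{L^q(\Omega)}.$$
This is the Friesecke–James–Müller theorem [13], in its $L^q$ form [14], after the substitution $y=G(s)^{1/2}x$. The constant is invariant under scaling and uniform in $s$.

**(S2)** If $Dz_k\rightharpoonup Dz$ in $L^2$ and $Dz_k$ generates $(\mu_x)$, then $\int M\,d\mu_x=M(Dz(x))$ almost everywhere for every minor $M$ of order one or two. Indeed, the same measure is generated by gradients with equi-integrable squares [15], and these minors are continuous in distributions.

**(S3)** A planar map $y\in W^{1,2}_{\rm loc}$ with $|Dy|^2\le\Lambda\det Dy$ satisfies Caccioppoli's inequality. Each component solves a divergence-form equation with measurable coefficients and ellipticity controlled by $\Lambda$ [16, Ch. 16]. Solutions of such equations satisfy the local $L^2$ to $L^\infty$ bound and the interior Hölder estimate, and nonnegative ones satisfy Harnack's inequality [17, Ch. 8].

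**(S4)** For periodic $\phi\in L^4$, the Hardy–Littlewood and Fefferman–Stein inequalities [18] give, on a period cube,
$$\|M_2\phi\|_4\le C\|\phi\|_4,\qquad \|\phi-\langle\phi\rangle_Q\|_4\le C\|\phi^\#\|_4 .$$
For periodic $v\in W^{1,2}_{\rm loc}$ and $\lambda>0$ there is a periodic $C\lambda$-Lipschitz map $\tilde v$ with
$$\|Dv-D\tilde v\|_2^2\le C\int_{\{|Dv|>\lambda\}}|Dv|^2 .$$
This is the truncation of [13, Prop. A.1], applied with the periodic maximal function.
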